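# A spectral formula for the free energy of the Derrida–Retaux model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recursion $X_{n+1}=(X_n^{(1)}+\dots+X_n^{(m)}-1)^+$, a simple model of depinning under strong disorder. Near the transition its free energy $F$ vanishes at a rate that depends on the tail of the initial law. We determine this rate without moment or regular-variation assumptions: $\log_m(1/F)$ is asymptotic to the diameter of the largest ball in $\mathbb R^3$ on which an explicit convolution form is nonnegative. For tails of the form $m^{-x}x^{-\alpha}$ this yields sharp asymptotics for every real $\alpha$. When $2<\alpha<4$, the constant involves the principal eigenvalue of the fractional Laplacian of order $\alpha-2$ in the unit ball. The proof rests on a change of variable after which the backward recursion preserves Pick functions.

**Key words:** Depinning, essential singularity, Pick functions, continued fractions, fractional Laplacian.

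**AMS Subject classification:** 60J80, 82B44, 82B27, 44A10, 47G20.

## 1. Introduction

The depinning of an interface from a random substrate is a standard test of how disorder changes a phase transition. Derrida and Retaux [9] reduced the strong-disorder regime of the hierarchical version of this problem to a recursion studied earlier by Collet, Eckmann, Glaser and Martin [7]. It takes place on an $m$-ary tree of height $n$:

- The leaves carry independent copies of a random integer $X_0\ge0$.
- Each inner vertex adds the amounts received from its children.
- It removes one unit, if there is one, and passes on the rest.

If $X_n$ is the amount leaving the root, the free energy is $F=\lim m^{-n}\mathbb EX_n$. Suppose $X_0$ equals a given variable $X^*\ge1$ with probability $p$, and $0$ otherwise. Then $F>0$ exactly when $p$ exceeds an explicit value $p_c$, and Derrida and Retaux predicted that
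$$\log(1/F)\sim K(p-p_c)^{-1/2}\qquad\text{as }p\downarrow p_c. \tag{1.1}$$

This behavior is not universal. For tails
$$\mathbb P(X^*=x)\sim c\,m^{-x}x^{-\alpha} \tag{1.2}$$
with $\alpha<4$, the exponent depends on $\alpha$. The available estimates identify that exponent, but leave $\log(1/F)$ undetermined up to an unbounded factor.

Our main result is one formula that covers all these cases, and irregular tails as well. Consider the measure on $\mathbb R^3$ that spreads the mass $((m-1)x-1)\,m^x\,\mathbb P(X_0=x)$ uniformly over the sphere of radius $\sqrt{x(x+1)}$, for each $x\ge1$. Let $R_*$ be the largest radius for which convolution with this measure, restricted to a ball, has norm at most $\mathbb P(X_0=0)$. We prove that
$$\log_m(1/F)\sim 2R_*\qquad\text{as }F\to0, \tag{1.3}$$
uniformly over a large class of initial laws. For instance, under (1.2) with $2<\alpha<4$,
$$\log_m\frac1F\sim 2\left(\frac{(m-1)\,c\,C_\alpha E_\alpha\,p_c^2}{p-p_c}\right)^{1/(\alpha-2)},\qquad C_\alpha=\frac{\pi}{2\,\Gamma(\alpha)\sin\frac{\pi(\alpha-2)}2}, \tag{1.4}$$
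where $E_\alpha$ is the principal Dirichlet eigenvalue of $(-\Delta)^{(\alpha-2)/2}$ in the unit ball of $\mathbb R^3$. We obtain equally sharp results for $\alpha=4$, $\alpha=2$ and $\alpha<2$. The law (1.1) is the special case in which the limiting operator is the Laplacian.

The closest earlier results are those of Chen, Dagard, Derrida, Hu, Lifshits and Shi [3]. They proved $\log(1/F)=(p-p_c)^{-1/2+o(1)}$ when $\mathbb E[(X^*)^3m^{X^*}]<\infty$, and found the exponent $1/(\alpha-2)$ for $2<\alpha\le4$. For $\alpha\le2$ one has $p_c=0$. There Hu and Shi [12] found the exponent $1/(2-\alpha)$ for $\alpha<2$, and doubly exponential decay for $\alpha=2$. Critical systems were analyzed in [5, 6]. Explicit families of solutions are known for continuous and geometric variants of the model [2, 4, 11]. See [10] for a survey of conjectures.

Our method comes from the work of Degond, Liu and Pego [8] on coagulation-fragmentation equations. They simplify a discrete model by an exact change of the transform variable. They also construct solutions by repeatedly inverting a quadratic map, an operation that preserves complete Bernstein functions, which are Pick functions [14]. Here a change of variable turns the recursion into $w_{n+1}=w_n^m+c_n\lambda$. Running this backward produces a Pick function of $-\lambda$, and the sign of its boundary values gives one half of (1.3).

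For the other half we compare the model with a continued fraction, using the classical link between continued fractions and positive matrices [1]. The quadratic form was suggested by inverse spectral theory. The continuum version of the model [4, 9] has the form of Simon's $A$-equation [15], whose solvability is a Gelfand–Levitan positivity condition [13]. We use no results from that theory.

Section 2 defines the form and states the main theorem, and Section 3 introduces the change of variable. Part I (Sections 4–5) contains a priori estimates. The two halves of (1.3) are proved in Part II (Sections 6–7). Part III (Section 8) derives the critical behavior.

## 2. The recursive model and its quadratic form

### 2.1. The recursion

Fix an integer $m\ge2$. Let $X_0$ take values in $\{0,1,2,\dots\}$, with finite mean, and write $P_x=\mathbb P(X_0=x)$. Define
$$X_{n+1}=\big(X_n^{(1)}+\dots+X_n^{(m)}-1\big)^+,$$
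where the $X_n^{(i)}$ are independent copies of $X_n$. With $G_n(s)=\mathbb Es^{X_n}$ and $c_n=G_n(0)^m$, this reads
$$sG_{n+1}(s)=G_n(s)^m+(s-1)c_n. \tag{2.1}$$
Since $\mathbb EX_{n+1}=m\,\mathbb EX_n-1+c_n$, the free energy exists and satisfies
$$m^{-n}\Big(\mathbb EX_n-\frac1{m-1}\Big)\le F\le m^{-n}\,\mathbb EX_n. \tag{2.2}$$
If $\hat X_0\le X_0$, coupling the two recursions gives
$$0\le F(X_0)-F(\hat X_0)\le\mathbb E(X_0-\hat X_0). \tag{2.3}$$

For $x\ge1$ put
$$\nu_x=((m-1)x-1)\,m^xP_x,\qquad |\nu|=\sum_{x\ge1}\nu_x,\qquad \delta=|\nu|-P_0\in[-1,\infty].$$
The only result about the model that we import is the following criterion ([7] for $m=2$; see [5] for general $m$):
$$F=0\quad\text{if and only if}\quad\delta\le0. \tag{2.4}$$

### 2.2. The quadratic form

Let $\omega_\ell$ be the uniform probability measure on the sphere of radius $\ell$ in $\mathbb R^3$, and let $\ell_x=\sqrt{x(x+1)}$. For real $u\in L^2(\mathbb R^3)$ with bounded support, set
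$$Q(u)=P_0\|u\|^2-\sum_{x\ge1}\nu_x\langle u,\omega_{\ell_x}*u\rangle.$$
We write "$Q\ge\gamma$ on $B_R$" if $Q(u)\ge\gamma\|u\|^2$ for all $u\in C_c^\infty(B_R)$, where $B_R$ is the ball of radius $R$. Only the terms with $\ell_x<2R$ contribute, so this inequality extends to $L^2(B_R)$. Define
$$R_*=\sup\{R:\ Q\ge0\text{ on }B_R\}.$$

Fix $D\ge2$. We call a law *nondegenerate* if $m\ge3$, or if $m=2$ and $P_1\le1-1/D$. Let $\mathcal C_D$ be the class of nondegenerate laws with $P_x\le D(1+x)^Dm^{-x}$ for all $x$.

**Theorem 2.1.** *For every $\varepsilon>0$ there is $F_0=F_0(m,D,\varepsilon)>0$ such that every law in $\mathcal C_D$ with $0<F<F_0$ satisfies*
$$\left|\frac{2R_*}{\log_m(1/F)}-1\right|\le\varepsilon.$$

**Remark.** Neither condition defining $\mathcal C_D$ can be dropped. If $m=2$ and $X_0\in\{1,2\}$, then $F\to0$ as $P_2\to0$, while $R_*$ stays bounded. If $X_0=x$ with probability $m^{-x/2}$ and $X_0=0$ otherwise, then $\log_m(1/F)\sim x/2$ as $x\to\infty$, while $2R_*\ge x$.

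### 2.3. Symbols and truncation

Suppose $|\nu|<\infty$. With the unitary Fourier transform and $\operatorname{sinc}y=\sin y/y$, we have $Q(u)=\int\sigma_0(|\xi|)|\hat u(\xi)|^2d\xi$, where
$$\sigma_0=\psi_0-\delta,\qquad \psi_0(k)=\sum_x\nu_x(1-\operatorname{sinc}k\ell_x)\asymp\sum_x\nu_x\min(1,k^2x^2). \tag{2.5}$$
In particular $\psi_0(tk)\lesssim(1+t^2)\psi_0(k)$. The symbols $\lesssim$ and $\asymp$ hide constants depending only on $m$ and $D$, unless stated otherwise.

We write $\delta_n,\psi_n,\sigma_n,Q_n$ for the same objects built from the law of $X_n$. We also put
$$a_n=G_n(m)-1,\qquad A_n=G_n(m)^{m-1},\qquad \Pi_n=A_0\cdots A_{n-1}.$$

**Lemma 2.2.** *Suppose $X_0$ is nondegenerate and $|\nu|<\infty$. Then every $X_n$ is nondegenerate, and*
$$a_n\le\mathbb E[X_nm^{X_n}]\le2(\delta_n+m), \tag{2.6}$$
$$\psi_n(k)+|\delta_n|\gtrsim\min(1,k^2/a_n^2),\qquad \psi_n(k)+|\delta_n|\gtrsim\min(1,k^2). \tag{2.7}$$

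*Proof.* For $m=2$ we have $\mathbb P(X_1=1)=P_1^2+2P_0P_2\le P_1^2+\frac12(1-P_1)^2\le\max(P_1,\frac12)$. So nondegeneracy persists, and it suffices to treat $n=0$.

Let $M=\mathbb E[X_0m^{X_0}]$. Then $a_0\le M$ and $(m-1)M=\delta+G_0(m)\le\delta+m+M/2$, which gives (2.6).

Next, $|\nu|+|\delta|\ge P_0$. Also $|\nu|\ge1-P_0$ if $m\ge3$, and $|\nu|\ge1-P_0-P_1$ if $m=2$. Hence $|\delta|\ge1/(4D)$ or $|\nu|\ge1/(4D)$. In the first case (2.7) is clear. In the second, note that $\sum_{x\le y}\nu_x\le2mya_0$. So $\nu$ puts mass at least $1/(8D)$ on $x>1/(16Dma_0)$. Since also $x\ge1$, both bounds follow from (2.5). ∎

The *truncation at $T$* is $\hat X_0=X_0\mathbf 1\{X_0\le T-1\}$. It preserves $\mathcal C_D$, and the remaining spheres have radius at most $T$. Its form satisfies
$$\hat Q(u)\ge Q(|u|),\qquad \hat Q(u)=Q(u)+\mathbb P(X_0>T-1)\|u\|^2\ \text{ for }u\in L^2(B_{(T-1)/2}). \tag{2.8}$$

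## 3. Pick functions and transforms

### 3.1. A change of variable

For $s$ near $m$, write
$$s=me^{-\tau},\qquad z=s^{-1/(m-1)},\qquad \lambda=z-z^m,\qquad w_n=zG_n(s).$$
Multiplying (2.1) by $z^m$ gives
$$\boxed{w_{n+1}=w_n^m+c_n\lambda.} \tag{3.1}$$
The relation $\lambda=z-z^m$ is the Fuss–Catalan equation, which also appears in [8]. At $\tau=0$ we have $z=z_c:=m^{-1/(m-1)}$, and $\lambda$ has a nondegenerate maximum $\lambda_c=z_c-z_c^m$ there. Hence
$$\lambda=\lambda_c-\beta\zeta^2,\qquad\beta>0,$$
for a holomorphic coordinate $\zeta=\tau+O(\tau^2)$ that is real on the real axis.

For small real $k$, put $\varphi=k/(m-1)$ and
$$s(k)=\frac{\sin m\varphi}{\sin\varphi}\,e^{-ik}.$$
On this curve $|s|\le m$, $\arg z=\varphi$ and $\operatorname{Im}z^m=\operatorname{Im}z$, so $\lambda$ is real. The curve is therefore the imaginary $\zeta$-axis, with $\zeta=ik+O(k^2)$.

Along the curve, $\tau=ik+bk^2+O(k^4)$ with $b=\frac{m+1}{6(m-1)}$. It follows that $\tau=\zeta-b\zeta^2+O(\zeta^3)$. Thus, for small $\kappa_0>0$,
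$$\operatorname{Re}\tau\ge(1-2b\kappa_0)\operatorname{Re}\zeta+\tfrac12b\kappa_0^2\qquad\text{if }|\zeta|=\kappa_0,\ \operatorname{Re}\zeta\ge0. \tag{3.2}$$

### 3.2. Boundary values

Assume $|\nu|<\infty$, and define $S_n(k)=\operatorname{Im}w_n/\operatorname{Im}z$ at $s=s(k)$.

**Lemma 3.1.** *There is a function $e(k)$, depending only on $m$ and tending to $0$ as $k\to0$, such that $|S_n(k)-\sigma_n(k)|\le e(k)\,\psi_n(k)$.*

*Proof.* Take $n=0$. Put $j_x=(m-1)x-1$ and $\rho=\sin m\varphi/(m\sin\varphi)$. Since $w_0=\sum_xP_xz^{-j_x}$,
$$S_0(k)=P_0-\sum_{x\ge1}\nu_xf_x(k),\qquad f_x(k)=\rho^x\,\frac{\operatorname{sinc}j_x\varphi}{\operatorname{sinc}\varphi}.$$
Only those $x$ with $j_x\ge1$ contribute. For them $j_x\varphi=kx'$, where $x/2\le x'\le x$ and $|x'-\ell_x|\le2$.

We use the bounds $|\rho^x/\operatorname{sinc}\varphi-1|\lesssim xk^2$, $|\operatorname{sinc}y|\le\min(1,1/y)$ and $|\operatorname{sinc}'y|\lesssim\min(y,1/y)$ for $y>0$. They give
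$$|f_x(k)-\operatorname{sinc}k\ell_x|\lesssim(x^{-1}+|k|)\min(1,k^2x^2).$$
On the other hand, $x(m^2-1)+j_x^2-1=(m-1)^2x(x+1)$. So $f_x(k)$ and $\operatorname{sinc}k\ell_x$ have the same coefficient of $k^2$, and their difference is $O(k^4)$ for each fixed $x$. These two estimates show that the difference is $o(1)\min(1,k^2x^2)$ as $k\to0$, uniformly in $x$. Now use (2.5). ∎

**Lemma 3.2.** *We have $\delta_n=\Pi_n\delta$, and $|S_n(k)|\le2^n\Pi_n|S_0(k)|$ for small $k$. For each $B$ there are $k_B,C_B>0$ with the following property. If $\delta_i\le B$ for $n\le i<n+j$, and $|k|\le k_B$, then*
$$S_{n+j}(k)=\frac{\Pi_{n+j}}{\Pi_n}\,S_n(k)\,e^{\theta},\qquad|\theta|\le C_B\,j|k|. \tag{3.3}$$

*Proof.* Since $\lambda$ is real on the curve, (3.1) gives $S_{i+1}=\mu_iS_i$ with the real factor
$$\mu_i=\sum_{l=0}^{m-1}w_i^l\,\overline{w_i}^{\,m-1-l}.$$
At $k=0$ we have $\mu_i=A_i$ and $S_i=-\delta_i$. In general $|\mu_i|\le(m/|s|)A_i\le2A_i$.

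If $\delta_i\le B$, then (2.6) bounds $G_i$ and $G_i'$ on $|s|\le m$. Hence $w_i$ differs by $O(k)$ from its value at $k=0$, which is at least $z_c$. Thus $\mu_i=A_i(1+O(k))$. ∎

The identity $\delta_{n+1}=A_n\delta_n$ goes back to [7]. Lemma 3.2 extends it from the point $s=m$ to a curve.

### 3.3. The backward recursion

Let $U=\{|\zeta|<\kappa_0,\ \operatorname{Re}\zeta>0\}$, with $\kappa_0$ small. The next lemma is a local form of the fact that roots and sums preserve complete Bernstein functions.

**Lemma 3.3.** *Given $N$ and numbers $c_n\in[0,1]$, the recursion*
$$W_N=z,\qquad W_n=(W_{n+1}-c_n\lambda)^{1/m}$$
*defines functions that are holomorphic in $U$, continuous on $\overline U$ and real on $[0,\kappa_0]$. They satisfy $0\le\arg W_n\le\pi/m$ when $\operatorname{Im}\zeta\ge0$.*

*Proof.* We use downward induction, and show in addition that $W_n\ge z_c$ on $[0,\kappa_0]$ and $\operatorname{Im}W_n>0$ in the open upper quarter-disc. The function $z=z_c+z_c\zeta/(m-1)+O(\zeta^2)$ has real Taylor coefficients, so it has all these properties.

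In the upper quarter-disc, $\operatorname{Im}(-\lambda)=\beta\operatorname{Im}\zeta^2\ge0$. So $W_{n+1}-c_n\lambda$ maps its interior into the open upper half-plane. On $[0,\kappa_0]$ this function is at least $z_c-\lambda_c=z_c^m$. Take the root with argument in $[0,\pi/m]$, and extend by reflection. ∎

# Part I. A priori estimates

## 4. Long-time behavior with zero free energy

We first show that systems with zero free energy die out at a uniform rate.

**Theorem 4.1.** *If $X_0$ is nondegenerate and $F=0$, then $\mathbb P(X_n>0)\le a_n\lesssim1/n$ for $n\ge1$.*

*Proof.* By (2.4) and Lemma 3.2, $\delta_i\le0$ for all $i$. Thus $a_i\lesssim1$ and $\sigma_i=\psi_i+|\delta_i|\lesssim1$. By Lemma 3.1 and (2.7), there is $k_1>0$ such that
$$\min(1,k^2/a_i^2)\lesssim S_i(k)\lesssim1\qquad\text{for }0<k\le k_1.$$
Taking $k=k_1/j$ in (3.3), with $k_1$ small, we obtain
$$\Pi_{i+j}/\Pi_i\lesssim1+j^2a_i^2. \tag{4.1}$$

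Let $i_0=1$, and let $i_{r+1}$ minimize $a_i$ over $2i_r\le i<3i_r$. Put $b_r=i_ra_{i_r}$. Since $a_i\lesssim\log A_i$, inequality (4.1) gives
$$b_{r+1}\le3\sum_{2i_r\le i<3i_r}a_i\lesssim1+\log(1+b_r).$$
Hence $b_r\lesssim1$ for all $r$.

By (2.1), $a_{i+1}\le(G_i(m)^m-1)/m\le A_ia_i$. So for $i_r\le i<i_{r+1}$ we get $a_i\le a_{i_r}\Pi_i/\Pi_{i_r}\lesssim1/i$, using (4.1) again. ∎

**Remark.** If $\delta=0$, it follows that $S_n(k_1/n)\asymp1$, and hence $\Pi_n\asymp1/\psi_0(1/n)$. This extends the product estimates of [5, 6] to every nondegenerate critical law.

**Corollary 4.2.** *For each $\eta>0$ there are $n_*$ and $L$ with the following property. If $X_0$ is nondegenerate and $F\le m^{-N}$, then $\mathbb P(X_n>0)\le\eta$ for $n_*\le n\le N-L$.*

*Proof.* Choose $n_*$ so that the bound in Theorem 4.1 at time $n_*$ is less than $\eta$. If no $L$ works, there are systems and times $n\ge n_*$ with $N-n\to\infty$ and $\mathbb P(X_n>0)>\eta$.

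The variables $Y_0=X_{n-n_*}$ have free energy $m^{n-n_*}F\to0$. By (2.2) their means are bounded, so a subsequence converges in law to a nondegenerate $\bar Y_0$. For each $i$ the iterates $Y_i$ converge in law to $\bar Y_i$. Fatou's lemma and (2.2) give $\mathbb E\bar Y_i\le1/(m-1)$. Thus $\bar Y_0$ has zero free energy, while $\mathbb P(\bar Y_{n_*}>0)\ge\eta$. This contradicts the choice of $n_*$. ∎

## 5. Limits of symbols

A *jump symbol* is a function $\psi(k)-d$, where $d\in\mathbb R$ and $\psi(k)=\int(1-\operatorname{sinc}kx)\,\varrho(dx)$ for a finite measure $\varrho$ on $(0,\infty)$. For a symbol $\sigma$ we write $Q_\sigma(u)=\int\sigma(|\xi|)|\hat u|^2d\xi$, and define $R_*(\sigma)$ as before.

**Proposition 5.1.** *Let jump symbols $\sigma^j$ converge locally uniformly to a function $\sigma$ that has a limit $\sigma(\infty)\in(0,\infty]$. Suppose $Q_\sigma\ge0$ on $B_{R_1}$, and let $R_2<R_1$. Then there is $\gamma>0$ such that $Q_{\sigma^j}\ge\gamma$ on $B_{R_2}$ for all large $j$. Moreover, $R_*(\sigma^j)\to R_*(\sigma)$.*

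*Proof.* *Step 1: High frequencies.* The average of $1-\operatorname{sinc}kx$ over $k\in[0,K]$ is at most $\min(1,K^2x^2)$, because $\int_0^y\operatorname{sinc}>0$ for $y>0$. Also, $1-\operatorname{sinc}y\gtrsim\min(1,y^2)$, and this function tends to $1$ as $y\to\infty$. Hence for all $K,\eta>0$ there is $L$ such that
$$1-\operatorname{sinc}kx\ge(1-\eta)\min(1,K^2x^2)\qquad\text{for }k\ge L,\ x>0.$$
Writing $\sigma^j=\psi^j-d^j$, we deduce that $\psi^j(k)\ge(1-\eta)K^{-1}\int_0^K\psi^j$ for $k\ge L$.

Choose $K$ with $\int_0^K\sigma>0$, and then $\eta$ small. Since $d^j\to-\sigma(0)$, there is $c>0$ such that $\sigma^j\ge c$ on $[L,\infty)$ for large $j$. The same bound holds for $\sigma$.

*Step 2: A null vector.* If the first claim fails, then along a subsequence there are $u_j\in C_c^\infty(B_{R_2})$ with $\|u_j\|=1$ and $\limsup Q_{\sigma^j}(u_j)\le0$. We may assume that $u_j\to u$ weakly, so that $\hat u_j\to\hat u$ locally uniformly. For every $L'\ge L$,
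$$\int_{|\xi|\le L'}\sigma|\hat u|^2+c\Big(1-\int_{|\xi|\le L'}|\hat u|^2\Big)\le0.$$
Thus $u\ne0$, $\int|\sigma||\hat u|^2<\infty$ and $Q_\sigma(u)\le0$.

By mollification, $Q_\sigma(v)\ge0$ for every $v\in L^2$ that is compactly supported in $B_{R_1}$ and satisfies $\int|\sigma||\hat v|^2<\infty$. By the Cauchy–Schwarz inequality, $u$ is $Q_\sigma$-orthogonal to all such $v$.

*Step 3: Too many null vectors.* Let $\chi$ be even, smooth and supported in $B_{(R_1-R_2)/3}$. Then
$$Q_\sigma(u*\chi)=Q_\sigma(u,\,u*\chi*\chi)=0.$$
Since $\hat u$ is entire and nonzero, the functions $u*\chi$ form an infinite-dimensional space. An orthonormal sequence $v_i$ in this space tends weakly to $0$, so $\hat v_i\to0$ locally uniformly. Hence $\liminf Q_\sigma(v_i)\ge c$, a contradiction.

The first claim gives $\liminf R_*(\sigma^j)\ge R_*(\sigma)$. Since $|\sigma^j(k)|\le C(1+k^2)$, we also have $Q_{\sigma^j}(u)\to Q_\sigma(u)$ for $u\in C_c^\infty$. This gives $\limsup R_*(\sigma^j)\le R_*(\sigma)$. ∎

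For each $R>\frac12$, fix $u_R\ge0$ in $C_c^\infty(B_R)$ with $\|u_R\|=1$ and $u_R>0$ on $\overline{B_{1/2}}$. Then for some $c_R>0$,
$$\langle u_R,\omega_\ell*u_R\rangle\ge c_R\qquad\text{for }0\le\ell\le1. \tag{5.1}$$

**Lemma 5.2.** *Consider a sequence $T\to\infty$ and nondegenerate laws supported in $[0,T-1]$. Put $Z=\psi_0(1/T)+|\delta|$. Then $Z\gtrsim T^{-2}$, and along a subsequence*
$$Z^{-1}\sigma_0(k/T)\to\sigma(k)\qquad\text{locally uniformly}. \tag{5.2}$$
*If $Q_\sigma\ge0$ on $B_R$ for some $R>\frac12$, then $\sigma(\infty)\in(0,\infty]$.*

*Proof.* The bound on $Z$ follows from (2.7). Consider the measure on $[0,1]$ with mass $Z^{-1}\nu_x(\ell_x/T)^2$ at the point $\ell_x/T$. By (2.5) its total mass is bounded. Pass to a subsequence along which it converges weakly to a measure $\mu$, and $\delta/Z\to d$. Then (5.2) holds with
$$\sigma(k)=\int_{[0,1]}\frac{1-\operatorname{sinc}kx}{x^2}\,\mu(dx)-d,$$
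where the integrand equals $k^2/6$ at $x=0$.

We have $\sigma(\infty)=\Lambda-d$, where $\Lambda=\int x^{-2}\mu(dx)\in[0,\infty]$. If $\Lambda=\infty$ we are done. Otherwise (5.1) gives $0\le Q_\sigma(u_R)\le\Lambda-d-c_R\Lambda$. This settles the case $\Lambda>0$. If $\Lambda=0$, the normalization forces $|d|=1$, and so $d=-1$. ∎

# Part II. The spectral formula

In this part, constants may also depend on $\varepsilon$ and on the subsequential limits chosen in the proofs, but not on $N$.

## 6. Positivity of the form with small free energy

**Theorem 6.1.** *Let $0<\varepsilon<1$. For all large $N$, every law in $\mathcal C_D$ with $F\le m^{-N}$ satisfies $Q\ge0$ on $B_{(1-\varepsilon)N/2}$.*

*Proof.* Suppose there is a sequence of counterexamples with $N\to\infty$. Put $T=(1-\varepsilon/2)N$, define $R_1>\frac12$ by $2R_1T=(1-\varepsilon/4)N$, and fix $R_2\in(\frac12,R_1)$.

*Step 1: Reduction.* Truncate the law at $T$. If $|\nu|$ then exceeds $2/c_{R_2}$, thin the law by multiplying $X_0$ by an independent Bernoulli variable, so that $|\nu|=2/c_{R_2}$. Until Step 4 we work with this modified law.

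It lies in $\mathcal C_D$ and satisfies $F\le m^{-N}$, and every $G_n$ is a polynomial. By (2.6) and Lemma 3.2, $\delta_n$ and $G_n(m)$ are bounded along the sequence for each fixed $n$. Pass to a subsequence for which (5.2) holds.

*Step 2: Approximation by a Pick function.* Fix a small $\kappa_0$ with $2b\kappa_0\le\varepsilon/8$. Put $\eta_1=b\kappa_0^2/4$ and $r=me^{-\eta_1}$. For a small $\eta$ to be chosen, take $n_*$ and $L$ from Corollary 4.2, and let $N'=\lfloor N-L\rfloor$. Then $1-c_n\le m\eta$ for $n_*\le n\le N'$.

On the disc $|s|\le r$, define $H_{N'}=1$ and
$$H_n(s)=\big(1+s(H_{n+1}(s)-1)+(s-1)(1-c_n)\big)^{1/m},\qquad n_*\le n<N'.$$
We have $r<m$ and $(1+y)^{1/m}=1+y/m+O(y^2)$. So if $\eta_2$ is small, and $\eta$ is small in terms of $\eta_2$, induction shows that each $H_n$ is holomorphic with $|H_n-1|\le\eta_2$.

By (2.1),
$$H_n^m-G_n^m=s\,(H_{n+1}-G_{n+1}),\qquad H_n(0)=G_n(0)>0.$$
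Hence $H_n-G_n$ vanishes at $s=0$ to order at least $N'-n$. With $N''=N'-n_*$, the Schwarz lemma gives
$$|H_{n_*}(s)-G_{n_*}(s)|\le C\,(|s|/r)^{N''}. \tag{6.1}$$

Let $W_n$ be given by Lemma 3.3, with terminal time $N'$. On the semicircle in $\partial U$ we have $|s|\le r$, by (3.2). There the functions $zH_n$ satisfy (3.1), and $|\arg zH_n|<\pi/m$. By downward induction, $zH_n=W_n$ on the semicircle.

For large $N$ we have $(1-2b\kappa_0)N''\ge2R_1T$. So (3.2) and (6.1) yield
$$|w_{n_*}-W_{n_*}|\le C\exp\big(-2R_1T\operatorname{Re}\zeta-\eta_1N''\big)\quad\text{on the semicircle}. \tag{6.2}$$

*Step 3: Positivity of the limit.* Let $u\in C_c^\infty(B_{R_1})$ be real, and put
$$h(y)=\int_{\mathbb S^2}\hat u(y\vartheta)\,\hat u(-y\vartheta)\,d\vartheta.$$
This function is even and entire, with $|h(y)|\le Ce^{2R_1|\operatorname{Im}y|}$. On the real line it is nonnegative and rapidly decreasing.

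Apply Cauchy's theorem in $U$ to $(w_{n_*}-W_{n_*})\,\zeta\,h(-iT\zeta)$. By (6.2), the semicircle contributes $O(e^{-\eta_1N''})$. On the diameter $\zeta=i\kappa$, the real part of $w_{n_*}-W_{n_*}$ is even in $\kappa$ and contributes nothing, while its imaginary part is odd. Since $\operatorname{Im}W_{n_*}\ge0$ for $\kappa\ge0$, we obtain
$$\int_0^{\kappa_0}\operatorname{Im}w_{n_*}\big|_{\zeta=i\kappa}\;\kappa\,h(T\kappa)\,d\kappa\ge-Ce^{-\eta_1N''}. \tag{6.3}$$

Here $\operatorname{Im}w_{n_*}=S_{n_*}(k)\operatorname{Im}z$, where $k=\kappa+O(\kappa^2)$. Substitute $\kappa=y/T$. Then $T\operatorname{Im}z\to z_cy/(m-1)$. By Lemmas 3.1 and 3.2,
$$\frac{S_{n_*}(k)}{\Pi_{n_*}Z}\to\sigma(y),\qquad\frac{|S_{n_*}(k)|}{\Pi_{n_*}Z}\le C(1+y^2).$$
Multiply (6.3) by $T^3/(\Pi_{n_*}Z)$, which is $O(T^5)$. Dominated convergence gives $\int_0^\infty\sigma(y)h(y)y^2\,dy\ge0$. That is, $Q_\sigma\ge0$ on $B_{R_1}$.

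*Step 4: Conclusion.* By Lemma 5.2 and Proposition 5.1, the form of the modified law is at least $\gamma Z$ on $B_{R_2T}$ for large $N$.

If thinning had occurred, then by (5.1) the normalized function $u_{R_2}(\cdot/T)$ would give this form a value at most $1-2<0$. So the modified law is just the truncation. Since $\gamma Z\gtrsim T^{-2}$ while $\mathbb P(X_0>T-1)$ is exponentially small, (2.8) shows that the original form is nonnegative on $B_{(T-1)/2}$. This is a contradiction. ∎

## 7. Small free energy with a positive form

**Theorem 7.1.** *Let $0<\varepsilon<1$. For all large $N$, every law in $\mathcal C_D$ with $Q\ge0$ on $B_{N/2}$ satisfies $F\le m^{-(1-\varepsilon)N}$.*

### 7.1. Relation to continued fractions

Let $q(t)=\sum_{x\ge1}q_xt^x$ be a formal power series with nonnegative coefficients. Define the matrix
$$K_{ij}=\mathbf 1\{i=j\}-\sum_{x\ge1}q_x\,\mathbf 1\{|i-j|\le2x\le i+j,\ \ i+j\text{ even}\},\qquad i,j\ge0.$$
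If $q_1<1$, set
$$\tilde q=\frac1{1-q_1}\left(\frac{q}{t(1-q)}-q_1\right). \tag{7.1}$$
Let $q^{[i]}$ denote the iterates of the map $q\mapsto\tilde q$, with $q^{[0]}=q$.

**Lemma 7.2.** *Suppose $(K_{ij})_{0\le i,j\le n}\ge\gamma I$ with $\gamma>0$. Then $q_1^{[i]}<1$ for $i<n$, and $\sum_{i<n}q_1^{[i]}\le\log(1/\gamma)$.*

*Proof.* Let $n\ge1$. Then $1-q_1=K_{11}>0$. With $M(v)=v(1-q(v^2))$, the generating function of $K$ is
$$\mathcal K(v,v')=\frac{M(v)-M(v')}{(v-v')(1-vv')}.$$
Equation (7.1) says that $1/M=v+v^{-1}-(1-q_1)\tilde M$. Therefore
$$\mathcal K(v,v')=(1-q(v^2))\,(1-q(v'^2))\,\big(1+(1-q_1)\,vv'\,\tilde{\mathcal K}(v,v')\big).$$
In matrix terms, $K=\mathsf L\,\big(1\oplus(1-q_1)\tilde K\big)\,\mathsf L^{\mathsf T}$, where $\mathsf L$ is lower triangular with unit diagonal.

The block of $\tilde K$ with indices up to $n-1$ is thus positive definite, and we may iterate. The last pivot of the given block is $\prod_{i<n}(1-q_1^{[i]})$. This pivot equals $y^{\mathsf T}Ky$ for a vector $y$ with last entry $1$, so it is at least $\gamma$. ∎

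### 7.2. Proof of Theorem 7.1

Suppose there is a sequence of counterexamples with $N\to\infty$. Put $T=(1-\varepsilon/2)N$ and $R_1=N/(2T)>\frac12$. By (2.3), truncation at $T$ changes $F$ by at most $m^{-T+o(T)}$. By (2.8), it preserves the hypothesis on $Q$.

It therefore suffices to show that $F\le m^{-T+o(T)}$ for the truncated laws, along a subsequence. By (2.4) we may assume $\delta>0$. Pass to a subsequence for which (5.2) holds. Then $Q_\sigma\ge0$ on $B_{R_1}$ by dominated convergence, and $\sigma(\infty)>0$ by Lemma 5.2.

*Step 1: The initial layer.* Choose $k_*$ so that the average $\bar\sigma$ of $\sigma$ over $[0,k_*]$ is positive, and let $B=2/\bar\sigma$. We claim that, for large $T$ and uniformly in $n\le T^{3/4}$,
$$\delta_n\le\Pi_nZ\le B,\qquad\frac{\sigma_n(k/T)}{\Pi_nZ}\to\sigma(k)\ \text{ locally uniformly in }k. \tag{7.2}$$

The inequality $\delta_n\le\Pi_nZ$ holds because $\delta\le Z$. Suppose that $\delta_i\le B$ for all $i<n$. Then (3.3) gives $S_n(k/T)=(1+o(1))\,\Pi_nS_0(k/T)$, uniformly in $n$ and for bounded $k$. Apply Lemma 3.1 at times $0$ and $n$, using $\psi_n\le\sigma_n+\Pi_nZ$. This gives the convergence in (7.2).

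The average of $\sigma_n$ over $[0,k_*/T]$ is at most $\mathbb P(X_n=0)\le1$, because $\int_0^y\operatorname{sinc}>0$. Hence $\Pi_nZ\bar\sigma/2\le1$, which completes the induction.

In this range of $n$ the numbers $a_n$ are bounded and $\Pi_n\lesssim T^2$. So $\sum_{n\le T^{3/4}}a_n\lesssim\log T$, and we can choose $n_0\le T^{3/4}$ with
$$a_{n_0}\lesssim T^{-3/4}\log T.$$
Put $Z'=\Pi_{n_0}Z$. By (7.2) and (2.7),
$$Z'\gtrsim\psi_{n_0}(1/T)+\delta_{n_0}\gtrsim T^{-1/2}(\log T)^{-2}.$$
In particular $a_{n_0}=o(Z')$. Proposition 5.1, applied to (7.2), gives
$$Q_{n_0}\ge\gamma Z'\quad\text{on }B_{T/2}. \tag{7.3}$$

*Step 2: From the form to the matrix.* For $i\ge0$ define the polynomial
$$q^i(t)=\sum_{x\ge1}q^i_xt^x,\qquad q^i_x=\tfrac12(m-1)\,m^x\,\mathbb P(X_{n_0+i}=x).$$
Write $q=q^0$, and note that $q(1)\lesssim a_{n_0}$. Let $K$ be the matrix of $q$, and let $N'=\lfloor T\rfloor-2$.

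The matrix $K$ splits according to the parity $\pi_0\in\{0,1\}$ of the indices $2l+\pi_0$. In each block, the coefficient of $-q_x$ is
$$\mathbf 1\{|l-l'|\le x\le l+l'+\pi_0\}. \tag{7.4}$$

Now test (7.3) with $u(y)=g(|y|)/(\sqrt{4\pi}\,|y|)$, where $g=g_l$ on $[l,l+1)$ for $0\le l\le N'/2$, and $g=0$ elsewhere. Then $\|u\|^2=\sum g_l^2$, and
$$\langle u,\omega_\ell*u\rangle=\frac1{2\ell}\iint g(r)g(r')\,\mathbf 1\{|r-r'|<\ell<r+r'\}\,dr\,dr'.$$
For $\ell=\ell_x$, the integral of this indicator over the cell $(l,l')$ equals (7.4), unless $|l-l'|$ or $l+l'$ is within $2$ of $x$. That affects $O(1)$ entries in each row.

The weight $\nu_x/(2\ell_x)$ at time $n_0$ equals $q_x(1+O(1/x))$, and it multiplies $O(x)$ entries in each row. So the symmetric matrices multiplying these weights in $Q_{n_0}$ and in $K$, summed over $x$, differ by a matrix with absolute row sums $O(q(1))$. Since also $\mathbb P(X_{n_0}=0)\le1$, we get for large $T$
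$$(K_{ij})_{0\le i,j\le N'}\ge\big(\gamma Z'-Cq(1)\big)I\ge T^{-1}I.$$
Lemma 7.2 now gives
$$\sum_{i<N'}q_1^{[i]}\le\log T. \tag{7.5}$$

*Step 3: Upper barrier.* Let
$$\Phi(y)=\frac{m-1}{2m}\left[\Big(1+\frac{2y}{m-1}\Big)^m-1\right].$$
Use (2.1) with $s=mt$, and bound $\mathbb P(X_{n_0+i}=0)$ by $1$. This gives
$$q^{i+1}_x\le[t^{x+1}]\,\Phi(q^i(t)),\qquad x\ge1, \tag{7.6}$$
where $[t^{x+1}]$ extracts a coefficient.

The coefficient of $y^j$ in $\Phi$ is at most $2^{j-1}/j!\le1$. Comparing with (7.1), we find by induction that $q^i_x\le q^{[i]}_x$. Equation (7.1) also gives $q^{[i]}_{x+1}\le q^{[i+1]}_x$. Therefore
$$q^i_x\le q_1^{[i+x-1]}\qquad\text{whenever }i+x\le N'. \tag{7.7}$$

*Step 4: Large sizes.* Split $q^i=I_i+O_i$, where $I_i$ contains the terms of degree at most $N'-i$. Let $t_0=\frac34$. By (7.5) and (7.7),
$$I_i(1)\le\log T,\qquad\sum_{i<N'}I_i(t_0)\le3\log T.$$
In (7.6), write $\Phi(q^i)=\Phi(I_i)+[\Phi(I_i+O_i)-\Phi(I_i)]$. Both parts have nonnegative coefficients, and $\Phi'(y)\le e^{2y}$ for $y\ge0$. So the numbers $o_i=t_0^{-(N'-i)}O_i(t_0)$ satisfy
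$$o_{i+1}\le\Phi(\log T)+o_i\exp\big(2I_i(t_0)+2O_i(t_0)\big),\qquad o_0\le q(1)\le1.$$

As long as $\sum_{j<i}O_j(t_0)\le1$, it follows that
$$o_i\le e^2T^6\big(1+T\Phi(\log T)\big)\le T^8.$$
Then $O_i(t_0)\le T^8t_0^{N'-i}$, so the condition persists up to $i=N'-\lceil\sqrt T\rceil$.

At that time, since $mt_0>1$, we have $\mathbb EX_{n_0+i}\lesssim q^i(t_0)\lesssim\log T$. By (2.2), $F\le m^{-T+o(T)}$, as required. ∎

### 7.3. Proof of Theorem 2.1

Let $0<\varepsilon<\frac12$, and suppose $N=\log_m(1/F)$ is large. Theorem 6.1 gives $2R_*\ge(1-\varepsilon)N$. If $2R_*>N/(1-2\varepsilon)$, then Theorem 7.1 would give $F\le m^{-(1-\varepsilon)N/(1-2\varepsilon)}<m^{-N}$, which is false. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

# Part III. From the spectral formula to critical behavior

## 8. Asymptotics at the transition

Let $X_0=X^*$ with probability $p$ and $X_0=0$ otherwise, where $X^*\ge1$ and $\mathbb P(X^*\ge2)>0$. Let $\nu^*$ and $\psi^*$ be built from the law of $X^*$. By (2.4),
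$$p_c=1/(1+|\nu^*|)\in[0,1).$$
Under (1.2) we have $\nu^*_x\sim c'x^{1-\alpha}$, where $c'=(m-1)c$.

Besides $E_\alpha$ for $2<\alpha<4$, we need two more constants attached to the unit ball of $\mathbb R^3$. Let
$$E_2=\inf\Big\{\int\log|\xi|\,|\hat u|^2d\xi:\ u\in C_c^\infty(B_1),\ \|u\|=1\Big\}.$$
This is finite because such $\hat u$ are uniformly bounded. For $\alpha<2$, let $\Lambda_\alpha$ be the norm on $L^2(B_1)$ of the operator with kernel $(4\pi)^{-1}|y-y'|^{-1-\alpha}$.

**Theorem 8.1.** *Assume (1.2) in parts (i)–(iv). As $p\downarrow p_c$, the following hold.*

*(i) If $2<\alpha<4$, then (1.4) holds.*

*(ii) If $\alpha=4$, then*
$$\log_m\frac1F\sim\pi p_c\left(\frac{c'\,|\log(p-p_c)|}{3(p-p_c)}\right)^{1/2}.$$

*(iii) If $\alpha<2$, then $p_c=0$ and $\log_m(1/F)\sim2\,(c'\Lambda_\alpha\,p)^{-1/(2-\alpha)}$.*

*(iv) If $\alpha=2$, then $p_c=0$. Let $T(p)$ be the least integer $T$ with $\sum_{x\le T}\nu^*_x\ge(1-p)/p$, and let $\gamma_E$ be Euler's constant. Then*
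$$\log_m(1/F)\sim2\,e^{E_2+\gamma_E-1}\,T(p).$$
*In particular $\log\log(1/F)\sim1/(c'p)$.*

*(v) For any $X^*$ with $p_c>0$,*
$$\sqrt{p-p_c}\;\log_m\frac1F\to2\pi p_c\Big(\frac16\sum_xx(x+1)\,\nu_x^*\Big)^{1/2}\in(0,\infty].$$
*Thus (1.1) holds if and only if $\mathbb E[(X^*)^3m^{X^*}]<\infty$.*

*Proof.* For $p$ near $p_c$ the laws lie in a fixed class $\mathcal C_D$. The free energy is an infimum of continuous functions of $p$, and it vanishes at $p_c$. So $F\to0$, and by Theorem 2.1 it remains to find $R_*$. In each case we rescale the symbol and apply the last assertion of Proposition 5.1.

1\. Suppose $p_c>0$. Then $\sigma_0=p(\psi^*-d)$, where
$$d=\frac{p-p_c}{p\,p_c}.$$
For $2<\alpha<4$, dominated convergence gives $\psi^*(k)\sim c'C_\alpha k^{\alpha-2}$ as $k\to0$, because
$$\int_0^\infty(1-\operatorname{sinc}y)\,y^{1-\alpha}\,dy=C_\alpha.$$
With $T=(c'C_\alpha/d)^{1/(\alpha-2)}$, the symbols $d^{-1}\psi^*(k/T)-1$ converge to $k^{\alpha-2}-1$. Hence $R_*/T\to E_\alpha^{1/(\alpha-2)}$, which proves (i).

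2\. For $\alpha=4$ we have $\psi^*(k)\sim\frac16c'k^2\log(1/k)$, and we take $T^2=c'\log(1/d)/(12d)$. If instead $\Sigma=\sum_xx(x+1)\nu_x^*$ is finite, then $\psi^*(k)\sim\frac16\Sigma k^2$, and we take $T^2=\Sigma/(6d)$.

In both cases the limit symbol is $k^2-1$. The principal Dirichlet eigenvalue of the unit ball is $\pi^2$, so $R_*/T\to\pi$. This proves (ii), and (v) when $\Sigma<\infty$. When $\Sigma=\infty$, bound $\psi^*$ below by its partial sums and apply the same calculation to each of them.

3\. For $\alpha\le2$, discard the spheres of radius greater than $CT$, where $T$ is the scale specified below and $C$ is a large constant. This does not change the form on $B_{CT/2}$.

If $\alpha<2$, take $T=(c'p)^{-1/(2-\alpha)}$. The rescaled symbols converge to
$$1-\int_0^Cx^{1-\alpha}\operatorname{sinc}kx\,dx.$$
For $R\le C/2$, the infimum of the corresponding form over unit vectors of $L^2(B_R)$ is $1-\Lambda_\alpha R^{2-\alpha}$. Taking $C$ large gives (iii).

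4\. If $\alpha=2$, take $T=T(p)$, and divide the symbol by $c'p$. Since $\sum_{x\le T}\nu_x^*=(1-p)/p+o(1)$, the limit is
$$\int_0^C(1-\operatorname{sinc}kx)\,\frac{dx}x-\log C.$$
On $B_R$ its form does not depend on $C$ once $C\ge2R$. As $C\to\infty$, the symbol tends to $\log k+\gamma_E-1$ and is dominated by a multiple of $1+|\log k|$. So the infimum over unit vectors on $B_R$ is $E_2-\log R+\gamma_E-1$. This proves (iv), since $c'\log T(p)\sim1/p$. ∎
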